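# Near Covers in the 1% Regime: constraint satisfaction and optimal agreement tests on bounded degree complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimum of a dense constraint satisfaction problem can be read off a random piece of constant size. We construct bounded degree simplicial complexes with the same property. It follows that every agreement test that is sound on the complete complex is sound on a complex of linear size, with an arbitrarily small loss. In particular we obtain linear size direct product tests on $k$-sets with soundness $k^{-\Omega(1)}$ for two queries and $e^{-\Omega(k)}$ for three. The proof assembles the local solutions into a nearly flat vector bundle, and shows that on suitable quotients of affine buildings such a bundle is nearly trivial.

## 1 Introduction

A local test is sound in the *99% regime* if an object that passes almost all checks is close to a perfect one. Dinur and Meshulam [DM] showed that the triangle test for covers is sound in this sense exactly on cosystolic expanders. One of their motivations was the *1% regime*, where an object passes a small fraction of the checks and should still correlate with a perfect one. They suggested that cover-stability could lead to derandomized agreement tests in this regime.

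On the complete complex the 1% regime is well understood. We show that there are bounded degree complexes that inherit this theory, with the same parameters.

**Local and global optima.** Put an arbitrary constraint on each face of a complex $X$. One can optimize the labels of the vertices inside a small piece of $X$, or over all of $X$ at once. For the complete complex the two optima are nearly equal [GGR, AVKK].

For a sparse complex they usually are not, and the reason is topological. A connected double cover of an expanding complex defines linear equations modulo $2$ on the edges. They can all be satisfied in any simply connected piece, while only about half can be satisfied globally.

**Theorem 1** (Main, informal; see Theorem 3). *There are bounded degree complexes on which the optimum of every constraint system is, up to an arbitrarily small error, its optimum on a random piece of constant size.*

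For the triangle test this gives soundness at every acceptance probability. A cochain that satisfies an $\varepsilon$ fraction of the triangle equations agrees with a coboundary on almost an $\varepsilon$ fraction of the edges (Corollary 4).

**Agreement tests.** An agreement test receives a function on each face of size $k$ and compares a few of them on their intersections. It has soundness $\varepsilon$ if acceptance with probability $\varepsilon$ forces many of the functions to be close to one global function. On the complete complex the two-query V-test has soundness $k^{-\Omega(1)}$ [DG, IKW], and the three-query Z-test has soundness $e^{-\Omega(k)}$ [DN]. Both orders of magnitude are optimal.

**Theorem 2** (Informal; see Corollary 6). *There are bounded degree complexes on which the V-test has soundness $k^{-\Omega(1)}$ and the Z-test has soundness $e^{-\Omega(k)}$.*

**Covers and flat bundles.** Excluding covers with few sheets is not enough for such bounds. Suppose $X$ has a cyclic cover of huge prime order. View each fiber as a circle and color its two halves. Let each face copy the colors of a random lift. As the lift goes around the circle, the colors on $k$ vertices change at most $2k$ times. So the tests accept with probability $1/\mathrm{poly}(k)$ because of a cover with very many sheets.

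This suggests replacing covers by flat vector bundles of small rank. Our proof has three steps.

1. The leading singular vectors of the constraints on the small pieces form a vector bundle with very small curvature.
2. Such a bundle is close to a flat one.
3. Our complexes carry no nontrivial flat bundle of small rank.

The local singular vectors are therefore restrictions of a bounded number of global functions, and the local optima can be chosen from a short global list.

### Motivation and earlier work

**Derandomized direct products.** Impagliazzo, Kabanets and Wigderson [IKW] gave polynomial size tests with inverse polynomial soundness. Dikstein and Dinur [DD1] and Bafna and Minzer [BM] reduced 1% agreement to a strong form of cover-stability. This led to linear size tests [DDL, BLM], which need $k\ge\exp(\mathrm{poly}(1/\varepsilon))$. The recent work [DOV] makes the relevant expansion constant polynomial. It also reports a construction of PCPs with inverse polylogarithmic soundness that bypasses this notion.

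Dikstein and Hopkins [DH] obtained exponentially small soundness for certain dense complexes. Hopkins and Ray [HR] raised the possibility of reaching $k^{-\Omega(1)}$ and $2^{-\Omega(k)}$ on their complexes of sub-polynomial degree. To our knowledge, exponentially small soundness was not known for any family whose size is a fixed polynomial in the number of vertices.

Our degree is a very large function of $k$, and we claim no new PCP.

**Property testing.** Constraint systems on high dimensional expanders can be approximated in polynomial time by semidefinite programming [AJT]. Theorem 1 gives an estimate from a constant number of queries. The double cover above shows that spectral expansion alone cannot do this.

**Methods.** Using the congruence subgroup property to exclude small covers is an idea of Chapman and Lubotzky [CL], developed in [DDL, BLM]. The cone argument in Section 4 follows [Gr, LMM, DM]. Local-to-global theorems for cocycles in the discrete metric appear in [EK, DD2], and for almost representations in the Frobenius norm in [DGLT]. Gaining a square by averaging is familiar from Kazhdan [Ka]. Low rank approximation and best responses are the standard tools of the dense case [FK, GGR].

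## 2 Formal definitions and statements of results

### 2.1 Preliminary definitions

A *box complex* with $d$ parts consists of disjoint finite sets $V_1,\dots,V_d$ and a probability distribution on finitely many *boxes*. A box is a product distribution $R=R_1\times\dots\times R_d$, where $R_i$ is a distribution on $V_i$ with rational values.

Let $\mu=\mathbb E_R R$. The support of $\mu$ is the set of top faces of a simplicial complex $X$ on $V=\bigcup V_i$. A random face of size $k$ is a uniform $k$-subset of a $\mu$-random top face.

The *degree* is at most $D$ if every $R_i$ is supported on at most $D$ vertices, and every vertex lies in between $1$ and $D$ boxes. Each vertex is then in at most $D^d$ top faces. A *bounded degree family* is a sequence of box complexes with $d$ and $D$ fixed and $|V|\to\infty$.

### 2.2 Local and global values

A *constraint system* over a finite alphabet $\Sigma$ is a real function $w(u,a)$ of a top face $u=(u_1,\dots,u_d)$ and of $a\in\Sigma^d$. Its global and local values are
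$$\mathrm{val}(w)=\max_{g:V\to\Sigma}\mathbb E_{u\sim\mu}\,w(u,g(u)),\qquad \mathrm{val}_R(w)=\max_{g:V\to\Sigma}\mathbb E_{u\sim R}\,w(u,g(u)).$$
The system has *width* at most $\Lambda$ if
$$w(u,a)=\langle W(u),\ \xi(a_1)\otimes\dots\otimes\xi(a_d)\rangle$$
for some Euclidean space $H$, vectors $\xi(a)\in H$ of norm at most $1$, and tensors $W(u)\in H^{\otimes d}$ of norm at most $\Lambda$. We need two examples.

- Every system with values in $[0,1]$ has width at most $|\Sigma|^{d/2}$. Take $\xi(a)=e_a$.
- Suppose $w(u,a)\in[0,1]$ depends only on $u$ and on the set $\{i:a_i=b_i(u)\}$, for some $b(u)\in\Sigma^d$. Then the width is at most $4^d$, for any $\Sigma$. Indeed, $w(u,a)=\sum_{S\subseteq[d]}c_S\prod_{i\in S}1[a_i=b_i(u)]$ with $|c_S|\le2^d$, and we take $\xi(a)=(e_0+e_a)/\sqrt2$ for a new symbol $0$. The same $\xi$ gives the same bound for averages of such systems.

**Theorem 3** (local value $\approx$ global value). *For every $d\ge2$ and $\Lambda,\gamma>0$ there is a bounded degree family of box complexes with $d$ parts, on which every constraint system of width at most $\Lambda$ satisfies*
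$$\mathbb E_R\,|\mathrm{val}_R(w)-\mathrm{val}(w)|\le\gamma .$$

For a group $G$, a $1$-cochain is a $G$-valued function on ordered edges with $\phi(v,u)=\phi(u,v)^{-1}$. Let $\|d_1\phi\|$ be the probability that $\phi(u,v)\phi(v,z)\phi(z,u)\ne1$ on a random triangle.

**Corollary 4.** *For every $q$ and $\gamma>0$ there is a bounded degree family with the following property. For every group $G$ of order at most $q$ and every $1$-cochain $\phi$, there is $g:V\to G$ such that*
$$\Pr_{uv}\big[\phi(u,v)\neq g(u)g(v)^{-1}\big]\le\|d_1\phi\|+\gamma .$$

### 2.3 Agreement tests

A *table* $f$ assigns a function $f_s:s\to\Sigma$ to each face $s$ of size $k$. For $\delta>0$ let
$$\mathrm{agr}_\delta(f)=\max_{g:V\to\Sigma}\ \Pr_s\big[f_s\text{ and }g|_s\text{ differ in at most }\delta k\text{ places}\big].$$

A *pattern* is a list of $k$-subsets of an $r$-element set. Its test picks a top face and a uniformly random injection of the $r$ points into it. It accepts if the functions on the resulting sets agree on their intersections. Write $\mathrm{acc}(f)$ for the acceptance probability. The complete complex is the case of a single top face.

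- The *V-test* uses two sets with $\lfloor\sqrt k\rfloor$ common points.
- The *Z-test* uses $A\cup B'$, $A\cup B$ and $A'\cup B$. Here the four sets are disjoint, $|A|=|A'|=k/10$ and $|B|=|B'|=9k/10$.

**Theorem 5** (transfer of agreement tests). *For every $r$ and $\gamma>0$ there is a bounded degree family with the following property. Fix a pattern on at most $r$ points and numbers $\delta,\varepsilon,\alpha>0$. Suppose that $\mathrm{acc}(f)\ge\varepsilon$ implies $\mathrm{agr}_\delta(f)\ge\alpha$ on every sufficiently large complete complex. Then on the family*
$$\mathrm{acc}(f)\ge\varepsilon+\gamma\quad\Longrightarrow\quad\mathrm{agr}_\delta(f)\ge\alpha-\gamma .$$

We use the following known results. For every $\delta>0$ there is $c>0$ such that, for all large $k$ divisible by $10$, on all sufficiently large complete complexes and over any alphabet:

- **(V)** if the V-test accepts with probability at least $\varepsilon\ge k^{-c}$, then $\mathrm{agr}_\delta(f)\ge c\,\varepsilon^{1/c}$ [DG, IKW];
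- **(Z)** if the Z-test accepts with probability at least $\varepsilon\ge e^{-ck}$, then $\mathrm{agr}_\delta(f)\ge c\,\varepsilon$ [DN].

Apply Theorem 5 with $\varepsilon/2$ in place of $\varepsilon$ and with $\gamma$ small in terms of $k$, and decrease $c$. This gives:

**Corollary 6.** *For every $\delta>0$ there is $c>0$ such that, for every large $k$ divisible by $10$, statements (V) and (Z) hold over any alphabet on a bounded degree family.*

### 2.4 The complexes: quotients of an affine building

Let $n\ge4d+4$ be divisible by $4$, let $p$ be a prime, and let $\mathbf G$ be the split group $\mathrm{Spin}_{2n}(\mathbb Q_p)$. It acts on its Bruhat–Tits building $\mathcal B$, preserving types and transitively on chambers. The types are the $n+1$ nodes of the diagram $\widetilde D_n$, which is a tree. See [AB, Ro] for background.

**Proposition 7.** *There are discrete cocompact subgroups $\Gamma\le\mathbf G$ of arbitrarily large covolume that have no nontrivial complex representation of dimension less than $2n$.*

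Fix such a $\Gamma$. It may have torsion, so we work on $\mathcal B$ with $\Gamma$-invariant objects.

Choose a path of $4d-3$ nodes in the diagram, and mark every fourth node, starting with the first. This gives $d$ marked nodes. Of the three nodes between any two consecutive marked nodes, put one in each of the sets $J_1,J_2,J_3$. Let $J_4,J_5,J_6$ be three further single nodes.

For a chamber, let $u_i$ be its vertex at the $i$-th marked node and $x_J$ its face of type $J$. Write $x_a=x_{J_a}$, and $x_A=(x_a)_{a\in A}$ for $A\subseteq\{1,\dots,6\}$.

A *random chamber* is a $\Gamma$-orbit of chambers, chosen with probability inversely proportional to the order of the stabilizer. Conditioning on a nonempty face means averaging uniformly over the finitely many chambers of $\mathcal B$ that contain it. By orbit counting, this preserves the expectation of invariant functions.

The link of a face is a join, with one factor for each component of the diagram after the types of the face are deleted. Hence:

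> **(P)** Given $x_J$, faces whose types lie in different components of the complement of $J$ are independent. In particular $u_1,\dots,u_d$ are independent given $x_A$, for any nonempty $A\subseteq\{1,2,3\}$.

Let $V_i$ be the set of $\Gamma$-orbits of vertices of the $i$-th marked type. Let the box of $x_1$ be the conditional distribution of the orbits of $u_1,\dots,u_d$. By (P) this defines a box complex $X_\Gamma$. Its degree is at most the maximal number of chambers at a vertex, which depends only on $n$ and $p$. Its number of vertices tends to infinity with the covolume.

We use the following form of the spectral expansion of $\mathcal B$.

**Lemma 8.** *There is $\lambda=O_n(p^{-1/2})$ such that the following holds for large $p$. Let $J,J',K$ be disjoint sets of types. Let $\varphi$ be a function of $(x_J,x_K)$ and $\psi$ a function of $(x_{J'},x_K)$, with values in a Euclidean space that may depend on $x_K$. If $K=\emptyset$, assume both are $\Gamma$-invariant. Then*
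$$\mathbb E\Big[\big\|\mathbb E[\varphi\mid x_{J'},x_K]-\mathbb E[\varphi\mid x_K]\big\|^2\ \Big|\ x_K\Big]\le\lambda^2\,\mathrm{Var}(\varphi\mid x_K),\tag{1}$$
$$\mathrm{Var}(\varphi\mid x_K)\le2\,\mathbb E\big[\|\varphi-\psi\|^2\ \big|\ x_K\big].\tag{2}$$

### 2.5 Nearly flat bundles

Norms of linear maps are Hilbert–Schmidt norms unless stated otherwise. A *contraction* is a map of operator norm at most $1$.

A *connection* of rank $m$ on $A\subseteq\{1,\dots,6\}$ consists of:

- an $m$-dimensional Euclidean space $E_v$ for each face $v$ of type $J_a$ with $a\in A$, and an action of $\Gamma$ by isometries $E_v\to E_{\gamma v}$;
- equivariant contractions $T_{vv'}:E_{v'}\to E_v$ for incident faces of different types, with $T_{v'v}=T_{vv'}^*$.

We abbreviate $E_a=E_{x_a}$ and $T_{ab}=T_{x_ax_b}$. The *curvature* of $T$ is
$$\kappa(T)=\mathbb E\sum_{a,b,c\text{ distinct}}\|T_{ab}T_{bc}T_{ca}-I\|^2 .$$
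A *frame* is a family of contractions $F_v:\mathbb R^m\to E_v$ with $F_{\gamma v}=\gamma F_v$. Let
$$e(T)=\min_F\ \mathbb E\sum_{a\ne b}\|F_a^*T_{ab}F_b-I\|^2 .$$
Thus $\kappa(T)$ plays the role of $\|d_1\phi\|$, and $e(T)$ that of the distance from the coboundaries.

**Theorem 9.** *For $m<2n$ there are $C$ and $p_0$, depending only on $n$, such that if $p\ge p_0$ then every connection of rank $m$ on $\{1,2,3\}$ satisfies $e(T)\le C\,\kappa(T)$.*

Section 3 derives Theorem 3 and its consequences from the three statements above. Theorem 9 is proved in Section 4. Lemma 8 and Proposition 7 are proved in Section 5.

## 3 Proof of Theorems 3 and 5

Fix $i$, and write $u=u_i$ and $t=(u_j)_{j\ne i}$. Let $H,H'$ be Euclidean spaces, and let $W(u,t):H'\to H$ be a $\Gamma$-invariant kernel with $\|W(u,t)\|\le1$. For nonempty $A\subseteq\{1,2,3\}$ define
$$W_A:L^2(t\mid x_A;H')\to L^2(u\mid x_A;H),\qquad (W_Ah)(u)=\mathbb E_t[W(u,t)h(t)\mid x_A].$$
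By (P), $\|W_A\|\le1$. The next result says that the ranges of these local operators are essentially contained in one global space of bounded dimension.

**Proposition 10.** *For every $\tau\in(0,1)$ there are $m_0,C_0$ such that the following holds if $2n>m_0$ and $p$ is large in terms of $n$ and $\tau$.*

*For every $W$ there are $m\le m_0$ and maps $\Phi(v):\mathbb R^m\to H$, $v\in V_i$, of operator norm at most $C_0$, with the following property. With probability at least $1-\tau$ over $x_1$, for every $h$ with $\|h\|\le1$ there is $\zeta$ in the unit ball of $\mathbb R^m$ with*
$$\|W_1h-\Phi\zeta\|_{L^2(u\mid x_1)}\le\tau .$$

**Proof.** We write $\approx$ for equality up to an error that tends to $0$ in probability as $p\to\infty$. All such statements are uniform in $\Gamma,H,H'$ and $W$. Let $s_1(A)\ge s_2(A)\ge\cdots$ be the eigenvalues of $W_AW_A^*$, padded with zeros. Their sum is at most $1$.

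*Step 1: the spectrum is nearly constant.* Let $A\subseteq A'$. Split the additional types of $x_{A'}$ into two sets $K$ and $K'$. Here $K$ consists of those in the component of $u$, once the types of $x_A$ are deleted.

First condition on $x_{K'}$. By (P) this does not change the law of $u$. The operator $W_AW_A^*$ is the average over $t$ of $W(\cdot,t)W(\cdot,t)^*$, which has norm at most $1$. By (1), the conditioning changes this average by at most $\lambda$ in root mean square.

Next condition on $x_K$. This does not change the law of $t$. The same argument applies to $W^*W$, which is an average over $u$ and has the same nonzero eigenvalues as $WW^*$. Hence
$$\mathbb E|s_j(A)-s_j(A')|^2\le4\lambda^2 .$$
Passing through $\{1,2\}$ gives $s_j(1)\approx s_j(2)$, so (2) gives $s_j(1)\approx s_j^*:=\mathbb E s_j(1)$. It follows that $s_j(A)\approx s_j^*$ for all $A$. Note that $s_j^*\le1/j$.

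Put $\theta=\tau^2/16$, $m_0=\lceil1/\theta\rceil$ and $\beta=\theta/m_0$. If $s_1^*\le2\theta$, take $m=0$ and we are done. Otherwise the sequence $s_j^*$ falls from above $2\theta$ to at most $\theta$ within $m_0$ steps. So there is $m<m_0$ with
$$s_m^*-s_{m+1}^*\ge\beta,\qquad s_{m+1}^*\le2\theta .$$
Call $x_A$ *regular* if $|s_j(A)-s_j^*|\le\beta/4$ for $j=m,m+1$. This happens with probability tending to $1$. For regular $x_A$, let $E_A$ be the span of the top $m$ eigenvectors of $W_AW_A^*$.

For regular $x_a$ let $\Phi_a(u):E_a\to H$ be evaluation at $u$. Every $\varphi\in E_a$ equals $W_a\psi$ for some $\psi$ with $\|\psi\|\le C_0\|\varphi\|$, where $C_0=2/\sqrt\beta$. So $\Phi_a(u)$ has operator norm at most $C_0$. For irregular $x_a$ set $E_a=\mathbb R^m$, with the trivial action, and $\Phi_a=0$. All these objects are equivariant.

*Step 2: restriction identifies the top spaces.* Take $A=\{1,2,3\}$, and let $\rho_a:E_a\to L^2(u\mid x_A;H)$ be given by $\Phi_a$. For regular $x_a$ it is restriction of functions. By (1),
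$$\rho_a^*\rho_a=\mathbb E[\Phi_a(u)^*\Phi_a(u)\mid x_A]\approx I .$$

Let $\varphi\in E_a$ be a unit eigenvector with eigenvalue $\sigma^2$, and let $\psi=W_a^*\varphi/\sigma$. Both functions are pointwise bounded by $C_0$. Apply (1), given $(x_a,u)$, to $t\mapsto W(u,t)\psi(t)$. This shows that the restricted functions satisfy $W_A\psi\approx\sigma\varphi$. Symmetrically, $W_A^*\varphi\approx\sigma\psi$. Therefore
$$W_AW_A^*\,\rho_a\varphi\approx\sigma^2\rho_a\varphi .$$
For regular faces, $\sigma^2$ exceeds the spectrum of $W_AW_A^*$ on $E_A^\perp$ by at least $\beta/2$. So $\rho_a\varphi$ is close to $E_A$. Since $\dim E_a=\dim E_A$, the map $\rho_a$ is close to an isometry *onto* $E_A$.

*Step 3: the connection.* Let $T_{ab}$ be the contraction nearest to
$$\mathbb E[\Phi_a(u)^*\Phi_b(u)\mid x_a,x_b].$$
The nearest contraction is unique, so $T$ is a connection. By (1) and Step 2 we have $T_{ab}\approx\rho_a^*\rho_b$, and therefore $T_{12}T_{23}T_{31}\approx I$. As everything is bounded, $\kappa(T)\to0$.

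By Theorem 9 there is a frame with $F_a^*T_{ab}F_b\approx I$. So each $F_a$ is nearly an isometry, and $\rho_1F_1\approx\rho_2F_2$. By boundedness,
$$\mathbb E\|\Phi_1(u)F_1-\Phi_2(u)F_2\|^2\to0 .$$
Define $\Phi(u)=\mathbb E[\Phi_1(u)F_1\mid u]$. This is $\Gamma$-invariant, so it is a function on $V_i$. By (2), conditioned on $u$,
$$\mathbb E\|\Phi_1(u)F_1-\Phi(u)\|^2\to0 .$$

Finally let $x_1$ be regular and $\|h\|\le1$. The projection $\varphi$ of $W_1h$ to $E_1$ has norm at most $1$, and $\|W_1h-\varphi\|\le\sqrt{3\theta}<\tau/2$. With $\zeta=F_1^*\varphi$ we have $\varphi\approx F_1\zeta\approx\Phi\zeta$, uniformly in $h$. $\square$

**Proof of Theorem 3.** By scaling we may assume $\Lambda=1$. Put $\tau=\min(\gamma/7d,\,1/2)$. Choose $n$, and then $p$, as in Proposition 10. We take the complexes $X_\Gamma$ with $\Gamma$ as in Proposition 7.

For each $i$, view $W(u_1,\dots,u_d)\in H^{\otimes d}$ as a map $H^{\otimes(d-1)}\to H$ into the $i$-th factor. Let $\Phi^i$ be given by Proposition 10. Let $N_i$ be a $\tau/C_0$-net of the corresponding unit ball, of size bounded in terms of $\tau$. For $\zeta\in N_i$ choose a *global* assignment $g_i^\zeta:V_i\to\Sigma$ such that
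$$g_i^\zeta(v)\ \text{ maximizes }\ a\mapsto\langle\Phi^i(v)\zeta,\ \xi(a)\rangle .$$

With probability at least $1-d\tau$, the conclusion of Proposition 10 holds at $x_1$ for every $i$. Let $R$ be such a box and let $(g_1,\dots,g_d)$ be any assignment. Fix $i$ and put $h(t)=\bigotimes_{j\ne i}\xi(g_j(u_j))$. Choose $\zeta\in N_i$ with $\|W_1h-\Phi^i\zeta\|\le2\tau$. The value of the assignment on $R$ is
$$\langle W_1h,\xi(g_i)\rangle\le\langle\Phi^i\zeta,\xi(g_i)\rangle+2\tau\le\langle\Phi^i\zeta,\xi(g_i^\zeta)\rangle+2\tau\le\langle W_1h,\xi(g_i^\zeta)\rangle+4\tau .$$
So replacing $g_i$ by $g_i^\zeta$ costs at most $4\tau$. Do this for $i=1,\dots,d$ in turn, starting from a local optimum. We find that $\mathrm{val}_R(w)$ is attained, up to $4d\tau$, by a member of a fixed list of $\prod|N_i|$ global assignments.

By (1) with $K=\emptyset$, the value on $R$ of a fixed global assignment differs from its global value by at most $\lambda$ on average. Apply this to each member of the list, and to a global optimum. The exceptional boxes contribute at most $2d\tau$, so
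$$\mathbb E_R|\mathrm{val}_R(w)-\mathrm{val}(w)|\le6d\tau+\Big(1+\prod|N_i|\Big)\lambda .$$
This is at most $\gamma$ for large $p$. $\square$

**Proof of Corollary 4.** Take $d\ge\max(3,4/\gamma)$. Let $w(u,a)$ be the fraction of pairs $i\neq j$ with $\phi(u_i,u_j)=a_ia_j^{-1}$. Its width is at most $q^{d/2}$.

In a box $R$, pick a random part and a random vertex $z$ in it. Set $g(v)=\phi(v,z)$ on the other parts of the box. An edge that avoids the part of $z$ is satisfied exactly when its triangle with $z$ is satisfied. So $\mathrm{val}_R(w)$ is at least the fraction of satisfied triangles in $R$, minus $2/d$. Average over $R$ and apply Theorem 3 with error $\gamma/2$. $\square$

**Proof of Theorem 5.** Take $d\ge\max(2,r,2r^2/\gamma)$ and apply Theorem 3 with $\Lambda=4^d$ and error $\gamma^2/8$. Given $f$, let $w(u,a)$ be the fraction of $k$-subsets $s\subseteq u$ on which $f_s$ and $a$ differ in at most $\delta k$ places. Then $w$ has width at most $4^d$, and $\mathrm{val}(w)=\mathrm{agr}_\delta(f)$.

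Suppose $\mathrm{acc}(f)\ge\varepsilon+\gamma$. With probability at least $\gamma/2$, the acceptance probability inside $R$ is at least $\varepsilon+\gamma/2$. By Markov's inequality, $|\mathrm{val}_R(w)-\mathrm{val}(w)|>\gamma/2$ with probability at most $\gamma/4$. Fix a box for which the first event occurs and the second does not.

For a suitable large $N$, choose $\pi:[d]\times[N]\to V$ that sends the uniform distribution on $\{i\}\times[N]$ to $R_i$. Define a table $f'$ on the complete complex on $[d]\times[N]$. On sets whose points have distinct first coordinates it is the pullback of $f$, and elsewhere it is arbitrary.

Up to $r$ random points have distinct first coordinates with probability at least $1-\gamma/2$. Conditioned on this, their images are distributed as in the test on $R$. So $\mathrm{acc}(f')\ge\varepsilon$, and some $g':[d]\times[N]\to\Sigma$ has agreement at least $\alpha$.

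For each vertex $v$ of the box, let $g(v)$ be the value of $g'$ at an independent random preimage of $v$. The expected value of $g$ on $R$ is at least $\alpha-\gamma/2$. Hence $\mathrm{val}(w)\ge\mathrm{val}_R(w)-\gamma/2\ge\alpha-\gamma$. $\square$

## 4 The 1-expansion of the building with orthogonal coefficients

In this section $C$ denotes constants that depend only on $n$. We repeatedly use the following observation. Suppose a product of boundedly many contractions between $m$-dimensional spaces is within $\epsilon$ of $I$. Then all their singular values are at least $1-\epsilon$, so each factor is within $C\epsilon$ of an isometry. Factors may therefore be moved to the other side, as adjoints, at a cost of $C\epsilon$.

**Claim 11.** *Take three disjoint nonempty sets of types in a building, possibly thin. The $2$-complex whose simplices are the mutually incident faces of these types is connected and simply connected.*

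**Proof.** Each chamber gives a triangle, and the triangles of adjacent chambers share an edge. So galleries trace paths, and the complex is connected. The chambers containing a given face are gallery connected, so every loop is homotopic to the trace of a closed gallery.

Closed galleries can be contracted by moves inside residues of rank two [Ro, Theorem 4.3]. Any two types miss one of the three sets. So such a residue is traced inside the star of one vertex, which is contractible. $\square$

Let $\mathsf A,\mathsf B$ be the sets $\{1,2,3\}$ and $\{4,5,6\}$, in either order. We will improve a connection by moving it from one to the other. Let $T$ be a connection on $\mathsf B$, and put
$$Q=\sum_{b,c,c'\in\mathsf B\text{ distinct}}\|T_{bc}T_{cc'}T_{c'b}-I\|^2,\qquad\kappa=\kappa(T)=\mathbb EQ .$$
For a face $v$ of type $J_a$ with $a\in\mathsf A$, let $\kappa_v=\mathbb E[Q\mid x_a=v]$.

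**Claim 12.** *There are equivariant $m$-dimensional spaces $E_v$, for $v$ as above, and equivariant maps $S_{ba}=S_{x_bx_a}:E_a\to E_b$ for $b\in\mathsf B$, each an isometry or zero, such that*
$$Q_a:=\sum_{b\ne c\in\mathsf B}\|S_{ba}^*T_{bc}S_{ca}-I\|^2\qquad\text{satisfies}\qquad\mathbb E[Q_a\mid x_a=v]\le C\kappa_v .$$

**Proof.** It suffices to treat one $v$ in each orbit, equivariantly for its finite stabilizer $\Gamma_v$. The link of $v$ is a finite building, whose Weyl group has size bounded in terms of $n$. Let $L$ be the complex of Claim 11 for this link and the types of $\mathsf B$. Expectations in this proof are conditional on $v$.

*Cones.* On each edge of $L$ replace $T$ by a nearest isometry $U$. On each triangle, both $\|T-U\|^2$ and the squared curvature of $U$ are at most $CQ$.

Fix a chamber of the link and a vertex $y_0$ of its triangle. For each vertex $y$ of $L$ take a minimal gallery from this chamber to $y$, and an edge path of bounded length from $y_0$ to $y$ along it. For an edge $yy'$, choose an apartment that contains the fixed chamber and the edge. By convexity it contains both galleries. By Claim 11, the loop formed by the two paths and the edge bounds a disc of at most $C$ triangles in that apartment.

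Let $F_y:\mathbb R^m\cong E_{y_0}\to E_y$ be transport by $U$ along the path. Then $\|F_y^*U_{yy'}F_{y'}-I\|$ is at most the sum of the curvatures of the triangles in the disc.

Now translate all paths and discs by a random element of the stabilizer of $v$ in $\mathbf G$, which is transitive on the chambers of the link. Every triangle of every disc becomes uniformly distributed. So some translate gives isometries $F_y$ with
$$\mathbb E\sum_{b\ne c}\|F_b^*T_{bc}F_c-I\|^2\le C\kappa_v.\tag{3}$$

*Equivariance.* If $\kappa_v$ exceeds a small constant, take $E_v=\mathbb R^m$ with the trivial action, and $S=0$. Otherwise view $F$ as an isometric embedding of $\mathbb R^m$ into the $L^2$ space of sections over the vertices of $L$, giving the three types equal weight. Let $\Pi_F$ be the projection onto its range.

Suppose $F'$ is another family of isometries satisfying (3). Then $Z_y=F_y^*F'_y$ satisfies $\mathbb E\|Z_b-Z_c\|^2\le C\kappa_v$. By (2), $Z_y$ is within $C\sqrt{\kappa_v}$ of a constant matrix in $L^2$. Hence $\|\Pi_F-\Pi_{F'}\|\le C\sqrt{\kappa_v}$.

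This applies to all translates of $F$ by $\Gamma_v$. The average of their projections is $\Gamma_v$-invariant and within $C\sqrt{\kappa_v}$ of $\Pi_F$. So it has exactly $m$ eigenvalues above $1/2$. Let $E_v$ be the span of the corresponding eigenvectors. It is $\Gamma_v$-invariant, and its inclusion $\iota$ is within $C\sqrt{\kappa_v}$ of $FO$ for some isometry $O:E_v\to\mathbb R^m$.

Let $\iota_y:E_v\to E_y$ be evaluation at $y$. Let $S_{yv}$ be its polar factor if $\iota_y$ is invertible, and zero otherwise. In both cases $\|S_{yv}-F_yO\|\le C\|\iota_y-F_yO\|$. The claim follows from (3). $\square$

**Claim 13.** *$T$ extends to a connection $\widehat T$ on $\{1,\dots,6\}$ with $\kappa(\widehat T)\le C\kappa$, whose restriction $T'$ to $\mathsf A$ satisfies*
$$\kappa(T')\le C(\kappa+\lambda^2)\,\kappa .$$

**Proof.** For notation take $\mathsf A=\{1,2,3\}$. Use the maps $S$ between $\mathsf A$ and $\mathsf B$. For distinct $a,a'\in\mathsf A$ put
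$$M_{aa'}=S_{4a}^*S_{4a'},\qquad T'_{aa'}=\mathbb E[M_{aa'}\mid x_a,x_{a'}],\qquad \overline M_{aa'}=\mathbb E[M_{aa'}\mid x_{\mathsf A}] .$$
Let $Y=Q_1+Q_2+Q_3$ and $\overline Y=\mathbb E[Y\mid x_{\mathsf A}]$. By Claim 12, $\mathbb EY\le C\kappa$.

Pointwise, $\|M_{aa'}-S_{ba}^*S_{ba'}\|^2\le CY$ for $b=5,6$. So (2) gives
$$\mathbb E\,\mathrm{Var}(M_{aa'}\mid x_a,x_{a'})\le C\kappa,\qquad \mathrm{Var}(M_{aa'}\mid x_{\mathsf A})\le C\overline Y.\tag{4}$$
The first bound and Claim 12 show that triangles meeting both $\mathsf A$ and $\mathsf B$ have mean squared curvature at most $C\kappa$. The first bound and (1) also give
$$\mathbb E\|T'_{aa'}-\overline M_{aa'}\|^2\le C\lambda^2\kappa.\tag{5}$$

The product $M_{12}M_{23}M_{31}$ equals $I$ when $S_{41},S_{42},S_{43}$ are isometries. Otherwise one of them is zero, and then $Y\ge1$. In both cases $\|M_{12}M_{23}M_{31}-I\|\le CY$.

Write each $M$ as $\overline M+(M-\overline M)$, and take the expectation of the product given $x_{\mathsf A}$. The terms linear in $M-\overline M$ vanish. By (4) the higher terms are at most $C\overline Y$. Thus
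$$\|\overline M_{12}\overline M_{23}\overline M_{31}-I\|\le C\,\overline Y.\tag{6}$$

It remains to bound $\mathbb E\overline Y^2$. The functions $Q_a$ and $Q$ are bounded and nonnegative, so their second moments are at most $C\kappa$. Apply (1) first given $x_a$, then use Claim 12, and then apply (1) with $K=\emptyset$:
$$\mathbb E\big(\mathbb E[Q_a\mid x_{\mathsf A}]\big)^2\le\mathbb E\big(\mathbb E[Q_a\mid x_a]\big)^2+C\lambda^2\kappa\le C\,\mathbb E\kappa_{x_a}^2+C\lambda^2\kappa\le C(\kappa^2+\lambda^2\kappa).$$
Together with (5) and (6), this bounds $\kappa(T')$. Since $\kappa$ is bounded, $\kappa(\widehat T)\le C\kappa$ follows. $\square$

**Proof of Theorem 9.** Since $e(T)$ is bounded, we may assume that $\kappa=\kappa(T)$ is below a small constant. Take $p$ so large that Claim 13 then at least halves the curvature.

Apply the claim to $T$ on $\{1,2,3\}$, obtaining $\widehat T$ and its restriction $T'$ on $\{4,5,6\}$. Apply it again to $T'$, obtaining $\widetilde T$ and its restriction $T''$ on $\{1,2,3\}$. Then $\kappa(T'')\le\kappa/4$. We show that
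$$\sqrt{e(T)}\le\sqrt{e(T'')}+C\sqrt\kappa.\tag{7}$$

Here $\approx$ means equality up to $C\sqrt\kappa$ in $L^2$. The connections $\widehat T$ and $\widetilde T$ agree on $\{4,5,6\}$, and both have curvature at most $C\kappa$. So for $a\in\{1,2,3\}$,
$$\widehat T_{a4}\widetilde T_{4a}\approx\widehat T_{a5}T'_{54}\widetilde T_{4a}\approx\widehat T_{a5}\widetilde T_{5a}.$$
By (2), the equivariant contraction $G_a=\mathbb E[\widehat T_{a4}\widetilde T_{4a}\mid x_a]$ satisfies $G_a\approx\widehat T_{a4}\widetilde T_{4a}$. Hence
$$G_a^*T_{ab}G_b\approx\widetilde T_{a4}\big(\widehat T_{4a}T_{ab}\widehat T_{b4}\big)\widetilde T_{4b}\approx\widetilde T_{a4}\widetilde T_{4b}\approx T''_{ab}.$$
If $F$ is a frame for $T''$ then $GF$ is a frame for $T$, and (7) follows from the triangle inequality.

Iterating gives connections $T^{(j)}$ on $\{1,2,3\}$ with $\kappa(T^{(j)})\le4^{-j}\kappa$ and
$$\sqrt{e(T)}\le\sqrt{e(T^{(j)})}+2C\sqrt\kappa .$$

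There are finitely many orbits of faces, and each finite stabilizer has finitely many representations of dimension $m$. So along a subsequence we may identify the spaces $E_v$ equivariantly and pass to a limit $T^\infty$. It has curvature zero, so all its maps are isometries and every triangle closes.

By Claim 11 applied to $\mathcal B$, the parallel sections of $T^\infty$ form an $m$-dimensional space, on which $\Gamma$ acts. By Proposition 7 this action is trivial. An orthonormal basis of parallel sections is then a frame, so $e(T^\infty)=0$. By continuity $e(T^{(j)})\to0$ along the subsequence, and $e(T)\le4C^2\kappa$. $\square$

## 5 Mixing and the choice of lattices

**Proof of Lemma 8.** This is the standard angle argument of [DJ]. We work in $L^2$ of the chambers containing $x_K$, or in the space of invariant functions if $K=\emptyset$.

For a set $Z$ of types outside $K$, let $P_Z$ be the projection that averages over residues of type $Z$. Its range is the intersection of the ranges of the $P_s$, $s\in Z$. Norms in this proof are operator norms.

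Every residue of rank two is a complete bipartite graph or a projective plane of order $p$. So $\|P_sP_{s'}-P_{\{s,s'\}}\|\le\eta:=p^{-1/2}$. With $N_s=I-P_s$, this gives
$$(N_s+N_{s'})^2\ge(1-\eta)(N_s+N_{s'}).$$
Summing over pairs, $\Delta=\sum_{s\in Z}N_s$ satisfies $\Delta^2\ge(1-n\eta)\Delta$. For large $p$ we get $\Delta\ge\frac12(I-P_Z)$.

Let $\Pi$ be the product of the $P_s$, $s\in Z$, in any order. These projections commute up to $2\eta$, so $\|N_s\Pi\|=O_n(\eta)$ for all $s\in Z$. Since $P_Z\Pi=P_Z$, it follows that $\|\Pi-P_Z\|=O_n(\eta)$. Consequently
$$\|P_ZP_{Z'}-P_{Z\cup Z'}\|=O_n(\eta)\qquad\text{for all }Z,Z'.$$

Take for $Z$ and $Z'$ the complements of $J'\cup K$ and $J\cup K$. Then $P_{Z\cup Z'}$ is the expectation given $x_K$, and (1) follows.

By (1), the conditional covariance of $\varphi$ and $\psi$ is at most $\lambda$ times the product of their standard deviations. Hence $\mathbb E[\|\varphi-\psi\|^2\mid x_K]\ge(1-\lambda)\mathrm{Var}(\varphi\mid x_K)$, which gives (2). $\square$

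**Proof of Proposition 7.** Let $\mathcal G$ be the spin group of the lattice $E_8^{\oplus n/4}$. The group $\mathcal G(\mathbb R)$ is compact. Over every $\mathbb Z_\ell$ the lattice is a sum of hyperbolic planes, so $\mathcal G$ is the simply connected Chevalley group of type $D_n$ over $\mathbb Z_\ell$. In particular $\mathcal G(\mathbb Q_p)=\mathbf G$.

Fix a prime $M\ne p$. For each prime $\ell\ne p$, let $K_\ell\le\mathcal G(\mathbb Z_\ell)$ be the closed subgroup generated by the root subgroups
$$U_{e_i-e_j}(\mathbb Z_\ell)\qquad\text{and}\qquad U_{\pm(e_i+e_j)}(M\mathbb Z_\ell),\qquad i\ne j .$$
It is open, and it equals $\mathcal G(\mathbb Z_\ell)$ for $\ell\ne M$. The reduction of $K_M$ modulo $M$ lies in $SL_n(\mathbb F_M)$, so its index tends to infinity with $M$.

Let $\Gamma=\mathcal G(\mathbb Q)\cap\prod_{\ell\ne p}K_\ell$. We use three published facts.

1. $\Gamma$ is discrete and cocompact in $\mathbf G$, and dense in $\prod K_\ell$ by strong approximation [PR, Chapters 5 and 7]. In particular its covolume tends to infinity with $M$.
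2. Every finite dimensional complex representation of $\Gamma$ agrees on a finite index subgroup with an algebraic representation of $\mathcal G$. This is Margulis superrigidity [Ma, Chapter VIII].
3. The profinite completion of $\Gamma$ is $\prod K_\ell$. The congruence kernel is central by Kneser [Kn], since the form has dimension at least $8$ and Witt index at least $2$ over $\mathbb Q_p$. It is then trivial by [PrR], since $\mathcal G$ is isotropic at the non-archimedean place $p$.

Consider a representation of $\Gamma$ of dimension less than $2n$. Nontrivial algebraic representations of $\mathcal G$ have dimension at least $2n$, so by fact 2 its image is finite. By fact 3 it extends continuously to $\prod K_\ell$. It remains to show that it is trivial on each $K_\ell$.

The subgroups $U_{e_i-e_j}(\mathbb Z_\ell)$ generate $SL_n(\mathbb Z_\ell)$. Consider the subgroup $\mathbb Z_\ell^{n-1}$ of unipotent matrices supported on the last column. Under $SL_{n-1}(\mathbb Z_\ell)$, every nontrivial character of it has an orbit of size at least $\ell^{n-1}-1\ge2n$. So the representation is trivial on this subgroup. Its conjugates generate $SL_n(\mathbb Z_\ell)$, so the representation is trivial there too.

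Finally, each element of $U_{e_i+e_j}(M\mathbb Z_\ell)$ is a commutator of an element of $U_{e_i-e_l}(\mathbb Z_\ell)$ with an element of $U_{e_l+e_j}(M\mathbb Z_\ell)$, for any $l\neq i,j$. The same holds for the negative roots. So all generators of $K_\ell$ act trivially. $\square$
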